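# The arctic curve of the domain-wall six-vertex model for all Δ < 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Colomo–Pronko conjecture on the arctic curve of the six-vertex model with domain-wall boundary conditions, for all positive weights with $\Delta<1$. It was previously known for $c\ge\max(a,b)$, where the model is stochastically monotone. We also prove that no macroscopic frozen region occurs inside the curve, and a sample-path large deviation principle that turns the assumptions of the tangent method into a theorem. As a corollary, the Ciucu–Krattenthaler dichotomy for boundary dents holds for all $\Delta<1$. The proofs use no stochastic monotonicity.

## 1. Introduction

Ciucu and Krattenthaler [CK] showed that two dents on the boundary of an Aztec diamond detect the arctic circle. The tiling count factorizes asymptotically if the segment joining the dents misses the circle, and does not if it crosses the circle. Assuming that an arctic curve exists, they deduced that it is this circle.

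Their argument is an instance of the tangent method of Colomo and Sportiello [CS], whose main purpose is to find arctic curves in models that are not determinantal. The central example is the domain-wall six-vertex model with weights $a,b,c>0$ and
$$\Delta=\frac{a^2+b^2-c^2}{2ab}<1 .$$
Its arctic curve was conjectured by Colomo and Pronko [CP], and for $\Delta<-1$ by Colomo, Pronko and Zinn-Justin [CPZ]. The conjecture has been proved in the following cases.

* For $\Delta=0$ it is the arctic circle (or ellipse) theorem [JPS, CEP].
* For $a=b=c$ it was proved by Aggarwal [A]. Bufetov and Obukhov [BO] recently found the whole limit shape at this point.
* For $c\ge\max(a,b)$ it was recently proved by Liao and Zhang [LZ], together with Airy fluctuations and a one-point upper-tail large deviation principle.

The proofs in [A, LZ] use stochastic monotonicity. They leave open the region $c<\max(a,b)$, which contains all weights with $1/2<\Delta<1$. There the paths bounding two of the frozen corners attract each other. Moreover, as Aggarwal points out, the tangent method does not exclude frozen regions inside the curve. This paper settles both questions.

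### The model

Each edge incident to $\{1,\dots,n\}^2$ is occupied or empty. At each vertex, the number of occupied west and south edges equals the number of occupied east and north edges. The left and top boundary edges are occupied, and the bottom and right ones are empty. A vertex has weight $a$ if it is empty or full, $b$ if it has just two collinear occupied edges, and $c$ otherwise. The measure $\mathbb P_n$ is proportional to the product of the weights. **We assume $\Delta<1$ throughout**, that is, $|a-b|<c$.

The occupied edges form up-right paths $p_1,\dots,p_n$, where $p_k$ enters in row $k$ and exits in column $n+1-k$. At a full vertex, called a *contact*, two consecutive paths touch and both turn. Extend each path horizontally to the left and vertically upwards.

We use $x+y$ as time. Let $y_k(s)$ be the ordinate of $p_k$ at time $s$, and put
$$g_k(s)=y_k(ns)/n,\qquad 0\le s\le 2 .$$
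We identify a function $g$ with the curve $\{(s-g(s),g(s))\}$.

For a closed interval $I\subset[0,2]$, let $\mathcal L(I)$ be the compact space of Lipschitz functions $I\to[0,2]$ with slopes in $[0,1]$, with the uniform norm. Let $\mathcal L_0$ consist of the $g\in\mathcal L([0,2])$ with $g(0)=0$ and $g(2)=1$. Its least element is $J(s)=\max(0,s-1)$, which runs along the bottom and right sides of the unit square. Each $g_k$ is within $O(k/n)$ of $\mathcal L_0$.

### The conjectured curve

Let $[u]$ denote $\sin u$, $u$ or $\sinh u$ according as $\Delta>-1$, $\Delta=-1$ or $\Delta<-1$. After rescaling the weights,
$$a=[A],\qquad b=[B],\qquad c=[A+B],\qquad A,B>0,$$
with $A+B<\pi$ in the first case. Put $\alpha=\pi/(A+B)$. Let $\Theta(u)=\sin\alpha u$ if $\Delta\ge-1$. If $\Delta<-1$, let $\Theta(u)=\vartheta_1(\alpha u)$, the Jacobi theta function with nome $e^{-\pi\alpha}$. Define
$$F(u)=\log\frac{\Theta(u)}{[u]},\qquad H(\xi)=-F'(\xi)-F'(A-\xi),\qquad \varphi(\xi)=\frac{[A+B]}{[A-\xi][B+\xi]},$$
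$$\ell_\xi(x,y)=(1-x)\varphi(\xi)+y\,\varphi(A-\xi).$$
The function $F$ is even and analytic for $|u|<A+B$.

The south-east arc conjectured in [CP, CPZ] is the envelope of the lines
$$\ell_\xi(x,y)=H(\xi),\qquad 0<\xi<A. \tag{1}$$
Let $g_*$ be the supremum of $J$ and the affine functions of $s$ that represent these lines. It is convex. We shall see that it lies in $\mathcal L_0$ and consists of a piece of the bottom side, the envelope, and a piece of the right side. Let $\Omega_{SE}$ be the closure of the region strictly between $J$ and $g_*$.

Reflecting the square in its vertical axis and complementing the horizontal edges preserves the boundary conditions and exchanges $a$ and $b$. So does the analogous map for the horizontal axis. These maps and their composition send the empty vertex state to the two straight states and the full state. They give the other three arcs and corner regions. Let $\Omega$ be the union of the four corner regions.

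### Results

**Theorem 1 (the arctic curve).** For every $\delta>0$ there is $\lambda>0$ such that, for all large $n$ and all $1\le k\le\lambda n$,
$$\mathbb P_n\big(\|g_k-g_*\|>\delta\big)\le e^{-\lambda kn},\qquad \mathbb P_n\big(\max(g_k-g_*)>\delta\big)\le e^{-\lambda n^2}.$$

All vertices south-east of $p_1$ are empty. So the case $k=1$, together with the symmetries, proves the conjecture.

Call a disc contained in the square *frozen* if all its vertices are in the same state.

**Theorem 2 (no frozen islands).** For every $\delta>0$ there is $\lambda>0$ such that, for large $n$, with probability at least $1-e^{-\lambda n}$ every frozen disc of radius $\delta n$ has its centre in $n\Omega$.

The free energy of a single path of slope $\nu$, and that of a curve $f$, are
$$\sigma(\nu)=\inf_{\tau\in\mathbb R}\Big[(1-\nu)\log\frac{b+ce^{\tau}}a+\nu\log\frac{b+ce^{-\tau}}a\Big],\qquad \mathcal S_I(f)=\int_I\sigma(f'(s))\,ds .$$
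Write $\mathcal S=\mathcal S_{[0,2]}$.

**Theorem 3 (the tangent method).** For each fixed $k$, the vector $(g_1,\dots,g_k)$ satisfies a large deviation principle with speed $n$ and rate function
$$\mathcal I(f)=\sum_{i=1}^k\big(\mathcal S(g_*)-\mathcal S(f_i)\big)\quad\text{if } f_i\in\mathcal L_0\text{ and } f_1\le\dots\le f_k\le g_*,$$
and $\mathcal I(f)=\infty$ otherwise.

Thus the outer paths behave as independent free paths against a rigid obstacle. In particular, the cheapest way for $p_1$ to reach a point of $\Omega_{SE}$ is along the two tangents from that point to the arc.

Finally, divide all vertex weights by $a$, and let $Z_n$ be the resulting partition function. Let $Z_n^{i,j}$ be the partition function when two more boundary edges are occupied: the bottom edge of column $n+1-i$ and the right edge of row $j$. Let $D_{i,j}$ be the total weight of a single path joining these two edges. For $(a,b,c)=(1,1,\sqrt2)$ it is $\sqrt2$ times the Delannoy number $D(i-1,j-1)$ that appears in [CK].

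**Corollary 4 (dents).** Let $i/n\to u$ and $j/n\to v$ with $0<u,v<1$. If the segment from $(1-u,0)$ to $(1,v)$ lies strictly below $g_*$, then $Z_n^{i,j}/(Z_nD_{i,j})\to1$. If some point of the segment lies strictly above $g_*$, the ratio is exponentially small.

The arctic curve is new for $c<\max(a,b)$. To my knowledge, Theorem 2 and the speed-$n^2$ bound are new outside the cases $\Delta=0$ and $a=b=c$, and Theorem 3 is new for every $\Delta\neq0$. We do not determine the fluctuations of the boundary or the limit shape inside it.

### Method

The usual tangent method moves one path, an effect of size $e^{O(n)}$. Attraction to the next path can be just as large. We move $k\gg1$ paths at once, which makes errors of size $e^{O(n)}$ negligible. This suffices to locate $p_k$ (Section 4).

To return to single paths, we use that the attraction is only apparent. Since $a<b+c$, the model is gauge equivalent to a stochastic one in which every contact is penalized (Lemma 3.1). It follows that, among the first many paths, some consecutive pair has very few contacts (Lemma 5.2). We cut the system between those two paths and resample.

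Several ingredients come from earlier work. Adding a path between two boundary points is Sportiello's two-refined tangent method, as used in [DR, CK, LZ]. The functional $\mathcal S$ and the form of the rate function come from the analysis of the tangent method in [DGR, DR]. Stochastic weights come from [GS, BCG], and Gibbs resampling from [CH, A]. The Laplace representation in Section 2 is due to Zinn-Justin [ZJ]. A finer comparison with a solvable reference weight, for $c\ge\max(a,b)$, appears in [LZ].

## 2. The partition function

Give the vertex $(x,y)$ the weights $[A-\xi_y-\zeta_x]$, $[B+\xi_y+\zeta_x]$, $[A+B]$ in place of $a,b,c$, where $-B<\xi_y+\zeta_x<A$. Divide all three by the first, and let $Z_n(\xi;\zeta)$ be the partition function.

**Lemma 2.1.** Uniformly in the parameters,
$$\log Z_n(\xi;\zeta)=\sum_{i<j}\big(F(\xi_i-\xi_j)+F(\zeta_i-\zeta_j)\big)-\sum_{i,j}F(B+\xi_i+\zeta_j)+O(n).$$

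*Proof.* The Izergin–Korepin formula [ICK] states that
$$Z_n(\xi;\zeta)=\frac{\prod_{i,j}[B+\xi_i+\zeta_j]}{\prod_{i<j}[\xi_j-\xi_i][\zeta_j-\zeta_i]}\,\det\big(\varphi(\xi_i+\zeta_j)\big).$$
By symmetry and continuity we may take both sequences strictly increasing.

Put $\gamma=(A+B)/2$. For $0<u<2\gamma$ we have $\varphi(u-B)=\int e^{(u-\gamma)x}\mu(dx)$, where in the three regimes $\mu$ is, respectively [ZJ],
$$\frac{\sinh((\pi/2-\gamma)x)}{\sinh(\pi x/2)}\,dx,\qquad e^{-\gamma|x|}dx,\qquad 2\sum_{x\in2\mathbb Z}e^{-\gamma|x|}\delta_x .$$
Let $\mu_0$ be $dx/\cosh\gamma x$ in the first two cases, and $\sum_{x\in2\mathbb Z}\delta_x/\cosh\gamma x$ in the third. Then $C^{-1}\mu_0\le\mu\le C\mu_0$ for a constant $C$.

For increasing sequences $(u_i)$ and $(v_j)$, Andréief's identity
$$\det\Big(\int e^{(u_i+v_j)x}\mu(dx)\Big)=\int_{x_1<\dots<x_n}\det(e^{u_ix_j})\det(e^{v_ix_j})\prod_j\mu(dx_j)$$
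has a positive integrand. Replacing $\mu$ by $\mu_0$ therefore changes the determinant by a factor in $[C^{-n},C^n]$.

Let $\psi(u)=\int e^{(u-\gamma)x}\mu_0(dx)$. In the first two cases $\psi(u)=2\alpha/\sin\alpha u$. In the third, Poisson summation gives
$$\psi(u)=\alpha\sum_{l\in\mathbb Z}\frac1{\sin(\alpha u+i\pi\alpha l)}=\alpha\,\frac{\vartheta_1'(0)}{\vartheta_4(0)}\,\frac{\vartheta_4(\alpha u)}{\vartheta_1(\alpha u)} .$$
The last equality holds because, as functions of $\alpha u$, both sides have period $i\pi\alpha$, antiperiod $\pi$, and the same poles and residues.

The determinant formulas of Cauchy and Frobenius [F] now give
$$\det\psi(u_i+v_j)=C_1^{\,n}\,\varpi\,\frac{\prod_{i<j}\Theta(u_j-u_i)\Theta(v_j-v_i)}{\prod_{i,j}\Theta(u_i+v_j)} ,$$
with a constant $C_1>0$. Here $\varpi=1$ in the first two cases and $\varpi=\vartheta_4\big(\alpha\sum_i(u_i+v_i)\big)/\vartheta_4(0)$ in the third. Since $\vartheta_4$ is positive and periodic on $\mathbb R$, we have $\log\varpi=O(1)$. Take $u_i=B+\xi_i$ and $v_j=\zeta_j$. ∎

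Put
$$\beta=\frac ba,\qquad \kappa=\frac ca,\qquad P(\xi)=\log\frac{[B+\xi]}{[A-\xi]},\qquad Q(\xi)=P(A-\xi).$$
Then $P'(\xi)=\varphi(\xi)$, $Q'(\xi)=-\varphi(A-\xi)$, and $P(0)=Q(A)=\log\beta$. Since $\Theta(B+\xi)=\Theta(A-\xi)$, we have $F(B+\xi)=F(A-\xi)-P(\xi)$.

Fix $0\le\xi<\xi'\le A$. Add to the homogeneous $n\times n$ square $k$ bottom rows with parameter $\xi$ and $k$ right columns with parameter $A-\xi'$. Call the partition function $Z_{n+k}(\xi,\xi')$. Lemma 2.1 and the last identity give
$$\log\frac{Z_{n+k}(\xi,\xi')}{Z_n}=kn\Big(P(\xi)+Q(\xi')+\int_\xi^{\xi'}H\Big)+O(n+k^2). \tag{2}$$
In particular,
$$\log\frac{Z_{n+k}}{Z_n}=kn\Lambda+O(n+k^2),\qquad \Lambda=2\log\beta+\int_0^AH. \tag{3}$$

## 3. Families of paths

A *path* on an integer time interval $[s,t]$ is an integer sequence $y(s),\dots,y(t+1)$ with increments in $\{0,1\}$. Its edge between times $r$ and $r+1$ is encoded by $e(r)=y(r)+y(r+1)$.

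A *$k$-family* is a $k$-tuple of paths with $e_1(r)<\dots<e_k(r)$ for all $r$. Its *end states* are the vectors $e(s)$ and $e(t)$. The coordinatewise minimum and maximum of two families are families.

The weight $w(y)$ of a family is the product of its vertex weights at times $s<r\le t$: $\beta$ for a straight vertex, $\kappa$ for a single turn and $1$ for a contact. If $N(y)$ counts the contacts, then
$$w(y)=\kappa^{-2N(y)}\prod_iw(y_i).$$

A path on $nI$ is *$\rho$-close* to $f$ if $|y(ns)/n-f(s)|<\rho$ on $I$. Families are compared coordinatewise. We suppress the rounding of times to integers.

For $0<\xi<A$ define $\tau$ by $e^\tau=[\xi]/[A-\xi]$. This is an increasing diffeomorphism from $(0,A)$ onto $\mathbb R$. The identity $[A][B+\xi]-[B][A-\xi]=[A+B][\xi]$ gives
$$X:=e^{-P(\xi)}=\frac a{b+ce^\tau},\qquad Y:=e^{-Q(\xi)}=\frac a{b+ce^{-\tau}} .$$
The hypothesis $\Delta<1$ implies
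$$\chi:=\Big(\frac{b+c}a\Big)^2>1 .$$

**Lemma 3.1 (hidden repulsion).** Fix $\xi\in(0,A)$. For every $k$, every time interval and every initial state,
$$\sum_y w(y)\,\chi^{N(y)}\,e^{-P(\xi)d_1(y)-Q(\xi)d_2(y)}\le C_\xi^{\,k}.$$
The sum is over $k$-families with that initial state, and $(d_1,d_2)$ is the sum of the displacement vectors of the $k$ paths.

*Proof.* Let $q=Xe^\tau/Y$. Multiply the weight of each vertex by $X$ if its east edge is occupied, by $Yq$ if its north edge is, and by $q^{-1}$ if its south edge is. The powers of $q$ telescope. So $w(y)$ is multiplied by $X^{d_1}Y^{d_2}$, up to a factor between $C_\xi^{-k}$ and $C_\xi^k$.

A lone path arriving horizontally now goes straight with weight $\beta X$ and turns with weight $\kappa Xe^\tau=1-\beta X$. One arriving vertically has weights $\beta Y$ and $\kappa Ye^{-\tau}=1-\beta Y$. A contact has weight
$$XY=\frac{a^2}{b^2+c^2+2bc\cosh\tau}\le\chi^{-1}.$$
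Hence, even with the factor $\chi$ included, the weights of the possible outputs of any vertex sum to at most $1$. Sum over the outputs, starting from the last time. ∎

We have $dP/d\tau=1-\beta X$ and $dQ/d\tau=-(1-\beta Y)$. Thus $P$ and $Q$ are strictly convex in $\tau$, and
$$\nu(\xi):=\frac{\varphi(\xi)}{\varphi(\xi)+\varphi(A-\xi)}=\frac{1-\beta X}{(1-\beta X)+(1-\beta Y)}$$
increases from $0$ to $1$ with positive derivative. The infimum in
$$\sigma(\nu)=\inf_\xi\big[(1-\nu)P(\xi)+\nu Q(\xi)\big]$$
is attained exactly when $\nu(\xi)=\nu$. So $\sigma$ is strictly concave. Being concave and upper semicontinuous, it is continuous on $[0,1]$, with $\sigma(0)=\sigma(1)=\log\beta$.

By Jensen's inequality and bounded convergence, $\mathcal S_I(f)$ is the infimum of $\mathcal S_I$ over the polygonal interpolations of $f$. Hence $\mathcal S_I$ is upper semicontinuous. Replacing a non-affine piece of $f$ by its chord strictly increases it.

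**Lemma 3.2 (one path).** For every $\varepsilon>0$ there is $R$ with the following property. If two vertices differ by $T(1-\nu,\nu)$ with $T\geq 0$ and $\nu\in[0,1]$, then the paths joining them within distance $R$ of the chord have total weight at least $\exp\big(T(\sigma(\nu)-\varepsilon)-R\big)$.

*Proof.* First drop the confinement. We claim that the total weight is at least $e^{T\sigma(\nu)-o(T)}$, uniformly in $\nu$. By compactness we may assume $\nu\to\nu_0$. If $\nu_0\in\{0,1\}$, use a path with at most one turn.

Otherwise $\nu_0=\nu(\xi)$ for some $\xi$. For one path, the transformed weights of Lemma 3.1 define a two-state Markov chain of directions, whose frequency of vertical steps is $\nu(\xi)$. Fix $\eta>0$ and run the chain for $(1-\eta)T$ steps. With probability tending to $1$, its displacement is $(1-\eta)T(1-\nu_0,\nu_0)+o(T)$. It can then be completed to the target with weight at least $e^{-C\eta T}$. Undoing the transformation and letting $\eta\to0$ proves the claim.

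Now cut the chord into pieces of duration between $R_0$ and $2R_0$, rounding ordinates down, and apply the claim to each piece. The slopes change by at most $1/R_0$, and each junction costs a bounded factor. Take $R_0$ large and then $R$ large. ∎

The next two lemmas show that finitely many paths are free at exponential order. In both, fix $I$, functions $f_1\le\dots\le f_k$ in $\mathcal L(I)$, and $\varepsilon>0$.

**Lemma 3.3 (upper bound).** There is $\rho>0$ such that, for large $n$ and every initial state,
$$\sum_{y\ \rho\text{-close to }f}w(y)\chi^{N(y)}\le\exp\Big(n\sum_i\mathcal S_I(f_i)+\varepsilon n\Big).$$

*Proof.* Divide $I$ into equal closed blocks. In each block, link $i$ to $i+1$ if $f_i$ and $f_{i+1}$ meet there, and call the resulting classes *clusters*. On that block, let $\bar\nu_i$ be the average, over the cluster of $i$, of the mean slopes of its functions. This defines step functions $\bar\nu_i$ on $I$.

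Let $s$ be an interior point at which all $f_i$ are differentiable. For a short block containing $s$, the cluster of $i$ is $\{l:f_l(s)=f_i(s)\}$. These functions have the same derivative at $s$, because they are ordered. Hence $\bar\nu_i\to f_i'$ almost everywhere as the mesh tends to zero. Fix a partition with
$$\sum_i\int_I\sigma(\bar\nu_i)\le\sum_i\mathcal S_I(f_i)+\varepsilon/4 .$$

For small $\rho$, paths in different clusters do not meet during a block. So $w\chi^N$ factorizes over blocks and clusters. To each factor apply Lemma 3.1, with $\xi$ chosen so that
$$(1-\bar\nu)P(\xi)+\bar\nu Q(\xi)\le\sigma(\bar\nu)+\varepsilon/(8k).$$
A cluster of $m$ paths on a block of length $t$ has total displacement $mtn(1-\bar\nu,\bar\nu)+O(\rho n)$. Multiplying the finitely many bounds and decreasing $\rho$ proves the lemma. ∎

**Lemma 3.4 (lower bound).** There is $\rho>0$ such that the following holds for large $n$. Let $(y^0_1,\dots,y^0_k,z)$ be a family on $nI$. Suppose that, after rescaling, $y_i^0$ is within $\rho$ of $f_i$ at both ends of $I$, and $z\ge f_k-\rho$ on $I$. Then
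$$\sum_y w(y)\,\kappa^{-2N(y_k,z)}\ge\exp\Big(n\sum_i\mathcal S_I(f_i)-\varepsilon n\Big).$$
The sum is over the $k$-families $y$ that are $\varepsilon$-close to $f$, have the end states of $y^0$, and make $(y,z)$ a family.

*Proof.* Let $\eta$ be small and $\rho=\eta/4$. Constants $C$ below do not depend on $\eta$.

Consider all tuples $y'$ in which $y_i'$ is $\rho$-close to $f_i-(k+1-i)\eta$. These paths are disjoint and lie strictly below $z$. Also $y_i'\le y_i^0$ at the first two and last two times. By Lemma 3.2, applied to the sides of fine polygonal interpolations, the total weight of these tuples is at least $\exp(n\sum_i\mathcal S_I(f_i)-\varepsilon n/2)$.

It remains to repair the end states. Write $nI=[s,t]$ and let
$$L_i(r)=\max\big(y_i^0(s),\ y_i^0(t+1)-(t+1-r)\big).$$
This is the lowest path with the endpoints of $y_i^0$. It has a horizontal arm followed by a vertical arm. The paths $L_i+i$ are disjoint and ordered. So $y_i^-=\min(y_i^0,L_i+i)$ defines a family, which has the end states of $y^0$ and satisfies $L_i\le y_i^-\le L_i+k$.

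Put $y=\max(y',y^-)$. This family has the required end states, and $(y,z)$ is a family.

The function $y_i'-L_i$ is nondecreasing on the first arm and nonincreasing on the second. It is at least $-(k+1)\eta n$ at both ends, and hence everywhere. The set $T_i=\{y_i'-L_i>k\}$ is therefore an interval, possibly empty, and $y_i=y_i'$ on it. Outside $T_i$, both $y_i-L_i$ and $y_i'-L_i$ lie in $[-(k+1)\eta n,k]$ and are monotone on each arm.

So outside $T_i$, each of $y_i$ and $y_i'$ has at most $C\eta n$ steps that differ from those of $L_i$, and at most $C\eta n$ turns. This has three consequences.

1. The path $y_i$ is $C\eta$-close to $f_i$, and $w(y_i)\ge e^{-C\eta n}w(y_i')$.
2. The family $(y,z)$ has at most $C\eta n$ contacts, since each contact is a turn of some $y_i$ outside $T_i$.
3. The map $y'\mapsto y$ is at most $\exp(C\eta\log(1/\eta)n)$-to-one. Indeed, $y_i'$ is determined by $y_i$, $T_i$, its initial value and its exceptional steps.

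Taking $\eta$ small completes the proof. ∎

## 4. Locating the curve

For a curve $g$, let $H_g(\xi)$ be the minimum of $\ell_\xi$ along $g$. It is continuous in $(g,\xi)$.

Deleting $p_1,\dots,p_k$ from a configuration $\omega$ leaves a domain-wall configuration $\omega'$ of size $n-k$. Since $p_k$ and $p_{k+1}$ have at most $2n$ contacts,
$$w(\omega)=w(p_1,\dots,p_k)\,w(\omega')\,e^{O(n)}\qquad\text{uniformly in }k. \tag{4}$$

**Proposition 4.1.** Fix $\xi\in(0,A)$ and $\delta>0$. There is $\lambda>0$ such that, for large $n$ and $0\le k\le\lambda n$,
$$\mathbb P_n\big(H_{g_{k+1}}(\xi)\ge H(\xi)+\delta\big)\le e^{-\lambda n^2}.$$

*Proof.* Enlarge the square as in (2), by rows $0,\dots,1-K$ and columns $n+1,\dots,n+K$. Outside the $K\times K$ corner, a straight vertex has weight $e^{P(\xi)}$ in a new row and $e^{Q(\xi')}$ in a new column.

Any configuration extends by $K$ paths that stay in the new rows and columns and turn once. Their weight is $\exp\big(Kn(P(\xi)+Q(\xi'))+O(K^2)\big)$. Comparing with (2) for $K=\lfloor\sqrt n\rfloor$ gives $\int_\xi^{\xi'}H\ge0$ for all $\xi<\xi'$. Thus $H\ge0$.

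Let $k=0$, and let $E$ be the event in the statement. Put
$$h=H(\xi)+\delta/2,\qquad u=h/\varphi(\xi),\qquad v=h/\varphi(A-\xi).$$
The line $\ell_\xi=h$ joins $(1-u,0)$ to $(1,v)$. Since $p_1$ visits $(1,1)$ and $(n,n)$, either $u,v<1$ or $E$ is empty for large $n$. Assume the former. As $v/(u+v)=\nu(\xi)$, the free energy of this segment is $uP(\xi)+vQ(\xi)$.

Choose $\xi'>\xi$ such that
$$6\varepsilon:=v\big(Q(\xi)-Q(\xi')\big)-\int_\xi^{\xi'}H>0 .$$
This is possible because the expression vanishes at $\xi'=\xi$ with derivative $\delta/2$.

Take $R$ from Lemma 3.2, a large integer $M$, and $K=\lfloor\eta n\rfloor$ with $\eta<u/(2M)$. For $1\le j\le K$ put
$$x_j=n-\lfloor un\rfloor+Mj,\qquad t_j=1+\lfloor(n-x_j)v/u\rfloor .$$
Let the $j$-th new path run along row $1-j$ to column $x_j$ and then up to $(x_j,1)$. It continues to $(n,t_j)$ within distance $R$ of the chord, then runs right to column $n+j$, and then up to the top.

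For $M$ large, these paths are disjoint. Inside the old square they lie in $\{\ell_\xi\le h+O(1/n)\}$ after rescaling, so they miss every configuration in $E$. By Lemma 3.2, the choices for each path have total weight at least
$$\exp\Big(n\big[(1-u)P(\xi)+uP(\xi)+vQ(\xi)+(1-v)Q(\xi')-3\varepsilon\big]-CK\Big),$$
with $C$ independent of $\eta$. Comparison with (2) gives
$$\mathbb P_n(E)\le\exp\big(-3\varepsilon Kn+C(n+K^2)\big).$$
Taking $\eta$ small proves the case $k=0$.

For $k\ge1$, the total weight of all $(p_1,\dots,p_k)$ is at most $e^{Ckn}$. By (3) and (4), the law of $\omega'$ is then at most $e^{Ckn}\mathbb P_{n-k}$. The rescaled first path of $\omega'$ is within $O(k/n)$ of $g_{k+1}$. Apply the case $k=0$ with $\delta/2$, and decrease $\lambda$. ∎

**Proposition 4.2.** For every $\delta>0$ there are $\lambda>0$ and $k_0$ such that, for large $n$ and $k_0\le k\le\lambda n$,
$$\mathbb P_n(\|g_k-g_*\|>\delta)\le e^{-\lambda kn}.$$

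*Proof.* **Step 1.** Let $g\in\mathcal L_0$ with $H_g\not\equiv H$. We show that there are $\rho,\lambda,C>0$ such that, for large $n$,
$$\mathbb P_n(\|g_{k+1}-g\|<\rho)\le e^{Cn-\lambda kn}\qquad(1\le k\le\lambda n). \tag{5}$$
If $H_g>H$ somewhere, this follows from Proposition 4.1. Otherwise $0\le H_g\le H$, and $3\varepsilon:=\int_0^A(H-H_g)>0$.

Take $0<\xi_0<\dots<\xi_M<A$. For $1\le i\le M$, let $z_i$ be a point of $g$ minimizing $\ell_{\xi_i}$, and let $s_i$ be its time. Up to an additive constant, $\ell_\xi(s-y,y)$ is a positive multiple of $y-\nu(\xi)s$. Since $\nu$ is strictly increasing, $s_1\le\dots\le s_M$. Put $s_0=0$ and $s_{M+1}=2$.

By taking $\xi_0$ near $0$, $\xi_M$ near $A$, and then a fine mesh, we can ensure that
$$P(\xi_0)+Q(\xi_M)+\sum_{i=1}^M\int_{\xi_{i-1}}^{\xi_i}\ell_\xi(z_i)\,d\xi\le\Lambda-2\varepsilon . \tag{6}$$

Let $(x^i,y^i)$ be the rescaled position at time $s_i$ of any one of $p_1,\dots,p_k$. Since $\ell_\xi=(1-x)P'(\xi)-yQ'(\xi)$, summation by parts gives
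$$\begin{aligned}&\sum_{i=0}^M\Big(P(\xi_i)(x^{i+1}-x^i)+Q(\xi_i)(y^{i+1}-y^i)\Big)\\&\qquad=P(\xi_0)+Q(\xi_M)+\sum_{i=1}^M\int_{\xi_{i-1}}^{\xi_i}\ell_\xi(x^i,y^i)\,d\xi+O(k/n).\end{aligned}$$
On the event in (5), the path lies below $g+\rho$. At a fixed time, $\ell_\xi$ increases with $y$. So by (6) this sum is at most $\Lambda-\varepsilon$, provided $\rho$ and $k/n$ are small.

Apply Lemma 3.1 with parameter $\xi_i$ on each interval $[ns_i,ns_{i+1}]$. The possible families $(p_1,\dots,p_k)$ then have total weight at most $\exp(kn(\Lambda-\varepsilon)+Ck^2)$. The last term also covers the extensions outside the square. Now (3) and (4) give (5).

**Step 2.** Some $g\in\mathcal L_0$ has $H_g\equiv H$. Otherwise, finitely many of the balls in (5) would cover a neighbourhood of $\mathcal L_0$. For a large fixed $k$ their total probability would tend to zero, which is absurd.

**Step 3.** We show that any such $g$ equals $g_*$. It lies above $J$ and above all the lines (1), so $g\ge g_*$.

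Let $z(\xi)=(x(\xi),y(\xi))$ minimize $\ell_\xi$ on $g$. The function $\xi'\mapsto\ell_{\xi'}(z(\xi))-H(\xi')$ is nonnegative and vanishes at $\xi$. So $z(\xi)$ solves the envelope equations
$$\ell_\xi(z)=H(\xi),\qquad \partial_\xi\ell_\xi(z)=H'(\xi).$$
This linear system is nonsingular because $\nu'>0$. Hence $z(\xi)$ is continuous, its times fill an interval, and $g=g_*$ on the closure of that interval.

The function $H$ is bounded, and $\varphi(\xi)\to\infty$ as $\xi\to A$. Therefore $y(\xi)\to0$ as $\xi\to0$, and $x(\xi)\to1$ as $\xi\to A$. So the envelope joins the bottom side to the right side. The rest of the monotone curve $g$ must follow those sides. Thus $g=g_*$, and $g_*$ has the form described in the introduction.

Finally, cover the compact set $\{g\in\mathcal L_0:\|g-g_*\|\ge\delta/2\}$ by finitely many balls from Step 1, and take $k_0$ large. ∎

Since $g_k\le g_{\lfloor\lambda n\rfloor}$ for $k\le\lambda n$, Proposition 4.2 proves the second bound of Theorem 1 after decreasing $\lambda$. The first bound remains to be proved for $k<k_0$.

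## 5. Resampling

Fix an interval $I$ of positive length. Let $N_i$ count the contacts of $p_i$ and $p_{i+1}$ during $nI$. Let $G_0$ be the sure event. For $j\ge1$, let $G_j$ be the event that $g_{j+1}-g_j>2|I|$ at the left end of $I$.

Let $j+m<n$. Condition on all paths other than $p_{j+1},\dots,p_{j+m}$, and on these $m$ paths outside $nI$, including their end states. Write $z=p_{j+m+1}$. On $G_j$, and for large $n$, the conditional law is proportional to
$$w(y)\,\kappa^{-2N(y_m,z)} \tag{7}$$
on the set of all $m$-families $y$ that have these end states and make $(y,z)$ a family. Indeed, no such family can reach $p_j$. The prescribed extensions outside the square add no constraint, because they are forced by the extension of $z$.

Put $C_\kappa=1+2|\log\kappa|$.

**Lemma 5.1 (comparison).** Let $f_1\le\dots\le f_{m+1}$ and $h_1\le\dots\le h_m\le f_{m+1}$ lie in $\mathcal L(I)$, with $h_i=f_i$ at both ends of $I$. Put
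$$D=\sum_{i\le m}\big(\mathcal S_I(h_i)-\mathcal S_I(f_i)\big).$$
For every $\varepsilon>0$ there is $\rho>0$ such that the following holds for large $n$ and all $j<n-m$.

Let $U$ be the event that $G_j$ holds and $(p_{j+1},\dots,p_{j+m+1})$ is $\rho$-close to $f$ on $I$. Let $V$ be the event that $(p_{j+1},\dots,p_{j+m})$ is $\varepsilon$-close to $h$ on $I$. Then
$$\mathbb E_n\big[\chi^{N_{j+1}+\dots+N_{j+m-1}}\,\kappa^{2N_{j+m}};\,U\big]\le e^{n(\varepsilon-D)}\,\mathbb P_n(V). \tag{8}$$
In particular,
$$\mathbb P_n(U,\ N_{j+m}\le\varepsilon n)\le e^{n(C_\kappa\varepsilon-D)}\,\mathbb P_n(V). \tag{9}$$

*Proof.* Condition as above, on data compatible with $U$. Let $W$ be the normalizing constant of (7). On the left of (8) the powers of $\kappa$ cancel. So Lemma 3.3 bounds the conditional expectation by
$$W^{-1}\exp\Big(n\sum_{i\le m}\mathcal S_I(f_i)+\varepsilon n/2\Big).$$
By Lemma 3.4, the conditional probability of $V$ is at least
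$$W^{-1}\exp\Big(n\sum_{i\le m}\mathcal S_I(h_i)-\varepsilon n/2\Big).$$
Compare the two bounds and average. ∎

**Lemma 5.2 (some pair has few contacts).** Given $I$, $\varepsilon,L>0$ and $m_0\ge1$, there is $K$ such that, for large $n$ and all $j<n-K$,
$$\mathbb P_n\big(G_j,\ N_{j+m}>\varepsilon n\text{ for all }m_0\le m<K\big)\le e^{-Ln}.$$

*Proof.* Apply (8) with $m=K$, $h_i=f_i$ and tolerance $1$. Cover the compact set of ordered $(K+1)$-tuples by finitely many of the resulting balls. Since $N_{j+K}\le2n$, for large $n$ we obtain
$$\mathbb E_n\big[\chi^{N_{j+1}+\dots+N_{j+K-1}};\,G_j\big]\le e^{2C_\kappa n}.$$
The exponent does not depend on $K$. By Markov's inequality, the probability in question is at most $e^{2C_\kappa n}\chi^{-(K-m_0)\varepsilon n}$. Since $\chi>1$, it suffices to take $K$ large. ∎

## 6. Proofs of Theorems 1 and 3

In this section $I=[0,2]$ and $j=0$.

**The variational problem.** A convex $h\in\mathcal L_0$ is the unique maximizer of $\mathcal S$ on $\{f\in\mathcal L_0:f\le h\}$. Indeed, a maximizer $f$ exists by upper semicontinuity. It is locally affine on $\{f<h\}$, since otherwise a short chord would improve it. On a component of that set it would be a chord of the convex function $h$, hence at least $h$. So the set is empty.

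Thus $\mathcal I$ is lower semicontinuous and vanishes only at $(g_*,\dots,g_*)$. This also explains the tangent picture. A maximizer required to pass below an additional point is convex, since any piece above a chord could be replaced by that chord. It is therefore the greatest convex function below both $g_*$ and the point.

The state space is compact, so it suffices to prove the large deviation bounds for small balls.

**Upper bound.** Suppose first that $\mathcal I(f)=\infty$. Then a small ball around $f$ has probability zero for large $n$, or at most $e^{-\lambda n^2}$ by the second bound of Theorem 1.

Now suppose $\mathcal I(f)<\infty$, and fix $\varepsilon>0$. Let $h^\delta=\max(g_*-\delta,J)$. The function $g_*-J$ is nondecreasing on $[0,1]$ and nonincreasing on $[1,2]$. So the derivatives of $h^\delta$ and $g_*$ differ by at most $2\delta$ in $L^1$. Choose $\delta$ with $\mathcal S(h^\delta)\ge\mathcal S(g_*)-\varepsilon$.

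Fix $L>\mathcal I(f)$. By Proposition 4.2 there is $m_0\ge k$ such that, for each fixed $m\ge m_0$ and large $n$,
$$\mathbb P_n(\|g_{m+1}-g_*\|>\delta)\le e^{-Ln}.$$
Take $K$ from Lemma 5.2. Outside an event of probability at most $Ke^{-Ln}$, some $m\in[m_0,K)$ satisfies
$$N_m\le\varepsilon n,\qquad \|g_{m+1}-g_*\|\le\delta . \tag{10}$$

Fix $m$. Let $\mathcal K$ be the compact set of ordered tuples $(f_1,\dots,f_{m+1})$ in $\mathcal L_0$ that extend $f$ and satisfy $\|f_{m+1}-g_*\|\le\delta$. For a tuple in $\mathcal K$, let $h$ maximize $\mathcal S$ among the curves of $\mathcal L_0$ below $f_{m+1}$. All the $f_i$, and also $h^\delta$, are competitors. Hence
$$\sum_{i\le m}\big(\mathcal S(h)-\mathcal S(f_i)\big)\ge\sum_{i\le k}\big(\mathcal S(h)-\mathcal S(f_i)\big)\ge\mathcal I(f)-k\varepsilon .$$

Apply (9) with the target $(h,\dots,h)$, and cover $\mathcal K$ by finitely many of the resulting balls. By compactness, for small $\rho$ and large $n$, these balls contain every outcome that satisfies (10) and has $(p_1,\dots,p_k)$ $\rho$-close to $f$. Summing over the balls and over $m$ gives
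$$\limsup_{n\to\infty}\frac1n\log\mathbb P_n\big((p_1,\dots,p_k)\text{ is }\rho\text{-close to }f\big)\le-\mathcal I(f)+(k+C_\kappa)\varepsilon .$$
This proves the upper bound.

The rate function has a positive infimum on $\{\|f_k-g_*\|\ge\delta\}$ for every $\delta>0$. This gives the first bound of Theorem 1 for the finitely many $k<k_0$, and **Theorem 1 is proved**.

**Lower bound.** Let $\mathcal I(f)<\infty$ and $\varepsilon>0$. Take $K$ from Lemma 5.2 with $m_0=k$ and $L=1$. For each $m\in[k,K)$, apply (9) with $(g_*,\dots,g_*)$ in the role of $f$ and with
$$h=(f_1,\dots,f_k,g_*,\dots,g_*).$$
Then $D=-\mathcal I(f)$. By Theorem 1, each of the events $U$ has probability tending to $1$. So for large $n$, the left side of (9) is at least $1/(2K)$ for some $m$. Therefore
$$\mathbb P_n\big((p_1,\dots,p_k)\text{ is }\varepsilon\text{-close to }f\big)\ge\frac1{2K}\,e^{-n(\mathcal I(f)+C_\kappa\varepsilon)} .$$
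This proves Theorem 3. ∎

## 7. Proof of Theorem 2

**Proposition 7.1.** For every $\delta\in(0,1)$ there is $\lambda>0$ such that, for large $n$,
$$\mathbb P_n\Big(\max_{1\le j<n}\|g_{j+1}-g_j\|>\delta\Big)\le e^{-\lambda n}.$$

*Proof.* It suffices to give an exponential bound for each $j$, uniformly in $j$. By Theorem 1 we may assume $j\ge\lambda'n$ for some $\lambda'>0$. Since $y_{j+1}-y_j\le n-j$, we may also assume $j\le(1-\delta)n$.

The gap $d=g_{j+1}-g_j$ is $1$-Lipschitz and equals $1/n$ at times $0$ and $2$. Suppose $\max d>\delta$. Fix a uniform grid on $[0,2]$ of mesh $r<\delta/10$, and let $s_0$ maximize $d(s)+\frac\delta4(s-1)^2$ over the grid. Then $d(s_0)>\delta/2$, so $s_0$ is an interior grid point, and
$$d(s_0+r)-2d(s_0)+d(s_0-r)\le-\delta r^2/2 .$$
For $I=[s_0-r,s_0+r]$, the event $G_j$ holds.

Put $\eta=\delta r^2/8$. At time $s_0$, either $g_{j+1}$ is at least $\eta$ above its chord on $I$, or $g_j$ is at least $\eta$ below its chord. There are finitely many possible $I$, so fix one.

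Consider the first alternative. Let $f_1\in\mathcal L(I)$ be at least $\eta$ above its chord at $s_0$. Define $h_1\le f_1$ by replacing $f_1$ with the chord on the component of $\{f_1>\text{chord}\}$ containing $s_0$. The point $s_0$ splits this component into two intervals of length at least $\eta$. The mean slopes of $f_1$ on them differ by at least $2\eta/r$. Strict concavity and compactness therefore give
$$\mathcal S_I(h_1)-\mathcal S_I(f_1)\ge D_0>0,$$
with $D_0$ independent of $f_1$.

Let $\varepsilon=D_0/(2C_\kappa)$, and take $K$ from Lemma 5.2 with $m_0=L=1$. Except with probability $e^{-n}$, on $G_j$ some $m<K$ has $N_{j+m}\le\varepsilon n$.

For each $m$, consider the compact set of ordered tuples $(f_1,\dots,f_{m+1})$ with $f_1$ as above. Apply (9) with the target $(h_1,f_2,\dots,f_m)$ and take a finite subcover. The first alternative then has probability at most $e^{-n}+Ce^{-D_0n/2}$, uniformly in $j$.

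For the second alternative, exchange $x$ and $y$. This preserves path weights and reverses the order of the paths. On $G_j$, the block $p_j,\dots,p_{j-m+1}$ cannot reach $p_{j+1}$, whose extension forces those of the block. So the reflected block has the conditional law (7), with the reflection of $p_{j-m}$ as $z$. Lemmas 5.1 and 5.2 use only this conditional law, so the same argument applies. ∎

*Proof of Theorem 2.* Two horizontally adjacent vertices cannot be in the same turning state. By the symmetries, it therefore suffices to treat empty discs. We may assume $\delta<1$.

Suppose that all gaps $\|g_{j+1}-g_j\|$ are at most $\delta$ and that $\|g_1-g_*\|<\delta/4$. By Proposition 7.1 and Theorem 1, this fails with exponentially small probability.

An empty disc of radius $\delta n$ contains a path-free antidiagonal segment of height more than $\delta n$, centred within $O(1)$ of the centre of the disc. The path $p_n$ passes above this segment. The segment cannot lie between two consecutive paths, so it lies below $p_1$. Hence the centre of the disc lies in $n\Omega_{SE}$. ∎

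## 8. Proof of Corollary 4

We first show that
$$Z_{n+1}/Z_n\le e^{n\mathcal S(g_*)+o(n)}. \tag{11}$$
A first path that is $\eta$-close to $J$ has $O(\eta n)$ turns, and hence $O(\eta n)$ contacts. For small $\eta$ there are at most $e^{C\eta\log(1/\eta)n}$ such paths. So
$$\mathbb P_{n+1}(\|g_1-J\|<\eta)\le\frac{Z_n}{Z_{n+1}}\,\beta^{2n}e^{C\eta\log(1/\eta)n}.$$
Since $\mathcal S(J)=2\log\beta$, the lower bound in Theorem 3 gives (11).

Add a bottom row and a right column. This identifies dented configurations with the configurations of size $n+1$ in which $p_1$ leaves the bottom row and joins the last column at the dents. Call this event $E$. The identification multiplies weights by $\beta^{2n-i-j}$, up to a constant.

Let $\bar g$ be the polygon through $(0,0)$, $(1-u,0)$, $(1,v)$ and $(1,1)$. Lemma 3.2 gives $\beta^{2n-i-j}D_{i,j}\ge e^{n\mathcal S(\bar g)-o(n)}$. By (11), any $E'\subset E$ therefore contributes to $Z_n^{i,j}/(Z_nD_{i,j})$ at most
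$$\mathbb P_{n+1}(E')\,e^{n(\mathcal S(g_*)-\mathcal S(\bar g))+o(n)}. \tag{12}$$

Among curves in $\mathcal L_0$ through $(1-u,0)$ and $(1,v)$, the unique maximizer of $\mathcal S$ is $\bar g$. So if $f_1$ passes through these points, then
$$\mathcal I(f_1,f_2)\ge\mathcal S(g_*)-\mathcal S(\bar g).$$
Equality requires $(f_1,f_2)=(\bar g,g_*)$ and $\bar g\le g_*$.

If the segment has a point strictly above $g_*$, equality is impossible. Theorem 3, compactness and (12) then show that the ratio is exponentially small.

Suppose instead that the segment lies strictly below $g_*$. The same reasoning shows that, up to an exponentially small error, we need only count configurations in which the extra path is near the segment and the next path is near $g_*$. For small neighbourhoods these two paths cannot meet, so the weight factorizes. The ratio is therefore
$$o(1)+\mathbb P_n(g_1\text{ is near }g_*)\cdot\mathbb P(\text{a single path between the dents is near the segment}).$$
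The first probability tends to $1$ by Theorem 1. The second tends to $1$ by Lemmas 3.2 and 3.3, strict concavity and compactness. ∎
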